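\documentclass{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}

\title[Square discriminants of random polynomials]{A nearly exponential bound for square discriminants of random polynomials}
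\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R=x^n+\omega_{n-1}x^{n-1}+\dots+\omega_0$ have independent bounded integer coefficients, with $\omega_1,\dots,\omega_{n-1}$ drawn from a fixed law $\mu$. Blachar, Breuillard and Kozma showed that if $\mu$ has large entropy, then $\disc(R)$ is a nonzero square with probability $O(1/\log n)$. We bound this probability by $\exp(-n/\log^6n)$, with no entropy assumption, whenever the differences of the atoms of $\mu$ have greatest common divisor at most $2$. This covers coefficients in $\{0,1\}$, in $\{\pm1\}$, or in any interval, and is optimal up to the power of $\log n$. When the greatest common divisor is $1$, the same bound holds for the probability that $R$ is irreducible with Galois group other than $\Sym(n)$. The proofs are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

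A random integer polynomial is expected to have the full symmetric group as its Galois group. When the coefficients are bounded and the degree grows, the hardest competitor to exclude has been the alternating group. This amounts to showing that the discriminant is rarely a square.

We work in the small box model of \cite{BBK}. Fix an integer $H\ge1$ and a probability measure $\mu$ on $\Z\cap[-H,H]$ with at least two atoms. Let
\[
R(x)=x^n+\omega_{n-1}x^{n-1}+\dots+\omega_0,
\]
where the coefficients are independent, $\omega_1,\dots,\omega_{n-1}$ have law $\mu$, and $\omega_0$ has any law on $\Z\cap[-H,H]$. The \emph{span} $s$ of $\mu$ is the greatest common divisor of the differences of its atoms. Thus $s=1$ if $\mu$ charges two consecutive integers, and $s=2$ for random signs.

Blachar, Breuillard and Kozma \cite[Theorem 1.1]{BBK} obtained the bound $O(1/\log n)$ for the probability of a square discriminant, assuming that the R\'enyi entropy $-\log\|\mu\|_2^2$ exceeds $12$. Their assumption requires more than $160{,}000$ atoms. Our main result needs only two, and gives a nearly exponential bound. We set aside the event $\disc(R)=0$, which can be far more likely because of double roots at $0$ or $\pm1$.

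\begin{thm}\label{thm:main}
Assume that $s\le2$. For all $n\ge n_0(\mu,H)$,
\[
\Pr(\disc(R)\text{ is a nonzero square})\le\exp(-n/\log^6n).
\]
More precisely, outside an event of at most this probability, either $\disc(R)=0$ or the primes dividing $\disc(R)$ to an odd power have product at least $(6/5)^n$.
\end{thm}

Only the logarithmic factor can be improved. Indeed, $1+x+\dots+x^n$ has the square discriminant $(n+1)^{n-1}$ when $n\equiv1\pmod4$. For such $n$, and coefficients uniform in $\{0,1\}$ or in $\{\pm1\}$, the probability is therefore at least $2^{-n}$.

\begin{cor}\label{cor:galois}
Assume that $s=1$ and $n\ge n_0(\mu,H)$. Outside an event of probability at most $\exp(-n/\log^6n)$, either $\disc(R)=0$ or every irreducible factor of $R$ of degree $d\ge6n/\log n$ has Galois group $\Sym(d)$. In particular,
\[
\Pr(R\text{ is irreducible and }\Gal(R)\ne\Sym(n))\le\exp(-n/\log^6n).
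\]
\end{cor}

Combined with known results, these statements have the following consequences.
\begin{itemize}[leftmargin=*]
\item If $\mu$ is uniform on $\{0,1\}$ and $\omega_0=1$, then $\Pr(\Gal(R)\ne\Sym(n))=\sqrt{2/(\pi n)}+O(1/n)$. Kogler \cite[Theorem 1.1]{Kogler} proved this formula for the probability that $R$ is reducible.
\item If the coefficients are uniform on at least $35$ consecutive integers, then given $\omega_0\ne0$ we have $\Gal(R)=\Sym(n)$ with probability $1-O(n^{-c})$. The same bound for irreducibility is in \cite{BKK}.
\item If the coefficients are uniform signs, the probability that $\disc(R)$ is a square, zero included, is asymptotic to $8\sqrt3/(\pi n^2)$ when $4\mid n+1$, and is $o(n^{-2})$ otherwise. These are the asymptotics for $\Pr(\disc(R)=0)$ found in \cite{PSZ}.
\end{itemize}

The main work is a sieve estimate which holds for every span. Let $d_p$ be the number of non-simple roots of $R$ in $\overline{\FF_p}$, counted with multiplicity. So $d_p\le2$ means that $R$ has at worst a single double root modulo $p$.

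\begin{thm}\label{thm:sieve}
For every $\mu$ and all $n\ge n_0(\mu,H)$,
\[
\Pr\bigg(\disc(R)\ne0\ \text{ and }\sum_{p\nmid s,\ d_p\ge3}d_p\log p>\frac n{\log^2n}\bigg)\le\exp(-2n/\log^6n).
\]
\end{thm}

I expect that the true bound in Theorem~\ref{thm:main} is $e^{-cn}$, for every $\mu$. I do not prove this, and the restriction on $s$ is a real limitation of the method. Modulo a prime dividing $s$, the polynomial $R$ is determined by $\omega_0$ and may, for example, equal $x^n$. Remark~\ref{rem:span} extends Theorem~\ref{thm:main} to odd spans under coprimality conditions. In the remaining cases we remove the entropy assumption of \cite{BBK} but keep its rate.

\begin{thm}\label{thm:all}
For every $\mu$, the probability that $\disc(R)$ is a nonzero square is $O(1/\log n)$.
\end{thm}

\subsection*{Related works}

Breuillard and Varj\'u \cite{BV} proved, under the Riemann hypothesis for Dedekind zeta functions, that $R$ is typically irreducible with Galois group containing $\Alt(n)$ when $\omega_0\ne0$. Unconditional versions for restricted classes of measures are due to Bary-Soroker and Kozma \cite{BK} and to Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}. Kogler \cite{Kogler} settled irreducibility for coefficients in $\{0,1\}$. None of these works separates $\Alt(n)$ from $\Sym(n)$.

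Bary-Soroker and Goldgraber \cite{BG} excluded square discriminants when the range of the coefficients tends to infinity, and Hokken \cite{Hokken} counted them among reciprocal polynomials with coefficients $\pm1$. The closest work is \cite{BBK}. From it we take the plan of studying the multiple roots of $R$ modulo many primes, with separate treatment of roots of small multiplicative order.

\subsection*{Idea of the proof and structure of the paper}

The proof in \cite{BBK} finds about $\frac12\log n$ primes modulo which $R$ has a double root, and plays them against an upper bound for $|\disc(R)|$. The chance of finding no ramified prime in such a range is expected to be only polynomially small. We use instead Minkowski's lower bound, which makes the discriminant $\Delta$ of the ring of integers of $\Q[x]/(R)$ exponentially large for \emph{every} separable $R$. If $\Delta$ is a square, then $d_p\ge3$ at every odd ramified prime, and Theorem~\ref{thm:sieve} says that such primes contribute too little. The passage to $\Sym(n)$ is the standard argument for fields of squarefree discriminant; see \cite{Kondo}.

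The condition $d_p\ge3$ has codimension two, so Theorem~\ref{thm:sieve} is a geometric sieve in the sense of Ekedahl \cite{Ekedahl}, for a box of bounded side. Its proof has three parts.

In \S\ref{sec:mix} we bound the concentration of $R$ modulo an arbitrary ideal of $\Z[x]$. The bound is sharp up to a constant factor for ideals of norm up to about $\exp(n/\log^5n)$, apart from cyclotomic obstructions. As in \cite{Konyagin,BV}, we use invariance under multiplication by $x$ and Dobrowolski's theorem. The new input is the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}.

In \S\ref{sec:large} we treat multiple roots of larger norm, where no union bound is possible. Auxiliary polynomials confine them successively to a surface, a curve and a short list of points. This is inspired by the polynomial method for curve tangencies \cite{ESZ}, and uses Occam's razor from learning theory \cite{BEHW} and a zero estimate in the spirit of \cite{Philippon}.

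In \S\ref{sec:resonant} we treat roots whose multiplicative order is small compared with their norm. Each order alone gives too small a saving, and we multiply the savings by a density increment argument on product sets, of a kind familiar from communication complexity.

We combine the three parts in \S\ref{sec:sieve} and deduce the main results in \S\ref{sec:proof}.

\subsection*{Notations}

The constants $c,C>0$, and implied constants, may depend on $\mu$ and $H$ and may change from line to line. We always assume that $n$ is large. Put
\[
\ell=\log n,\qquad \tau=n\ell^{-5}(\log\ell)^{5/2},\qquad \eps=c_0/\log\ell,
\]
where the absolute constant $c_0$ is so small that $9\eps m\le\varphi(m)$ whenever $\varphi(m)\le n$. Let $\BB$ be the set of integer polynomials of degree at most $n$ with coefficients in $[-H,H]$. We write $\Phi_m$ for the cyclotomic polynomials, $M(\cdot)$ for the Mahler measure, and $\Z[x]_{<k}$ for the polynomials of degree less than $k$. For an ideal $\bb$ of $\Z[x]$ we write $\Nm\bb=|\Z[x]/\bb|\le\infty$ and $(\bb:g)=\{f: fg\in\bb\}$.

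\section{Preliminaries}

\subsection{Sizes and heights}

The \emph{size} of a nonzero integer polynomial is the largest of $1$, its total degree, and the logarithm of the sum of the absolute values of its coefficients. The following facts are standard; the number of variables is bounded throughout.

\begin{fact}\label{fact:size}
A polynomial $G$ of size at most $S$ has $O(S)$ prime factors, and its divisors have size $O(S)$. Its resultant with a polynomial $G_1$ of size at most $S_1$, in a variable on which $G$ depends, lies in the ideal $(G,G_1)$ and is zero or has size $O(SS_1)$. In $k$ variables there are $\exp(O(S^{k+1}))$ polynomials of size at most $S$.
\end{fact}

\begin{fact}[Dobrowolski \cite{Dob}]\label{fact:dob}
If $0\ne g\in\Z[x]$ has degree at most $n$ and $\log M(g)<c(\log\ell/\ell)^3$, then $g$ is, up to sign, a power of $x$ times a product of cyclotomic polynomials.
\end{fact}

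\subsection{Points}

A \emph{point} above a prime $p\nmid s$ is a maximal ideal $\m=(p,\pi)$ of $\Z[x]$, where $\pi\ne x$ is monic and irreducible in $\FF_p[x]$. Its \emph{weight} is $w(\m)=\deg\pi\log p$. Its \emph{order} $\ord\m$ is the multiplicative order of a root of $\pi$. We have $\Phi_m\in\m$ if and only if $m/\ord\m$ is a power of $p$, possibly $1$. We call $\m$ \emph{resonant} if
\[
w(\m)>\eps\varphi(\ord\m).
\]
Let $\mult_\m(f)$ be the exponent of $\pi$ in $f\bmod p$. If it is at least $2$, that is, if $f,f'\in\m$, then $\m$ is a \emph{multiple point} of $f$.

\begin{lem}\label{lem:points}
\begin{enumerate}[label=(\alph*)]
\item There are $O(e^{3w})$ sets of points of total weight at most $w$.
\item If $f\in\BB$ is separable, its multiple points containing $\Phi_m$ have total weight at most $3\varphi(m)\ell$.
\item Let $g$ be a product of cyclotomic polynomials with $\deg g\le n$. Let $\mathcal O(g)$ be the set of divisors of the integers $m'$ with $\Phi_{m'}\mid g$. Every point containing $g$ has its order in $\mathcal O(g)$, and $9\eps\sum_{m\in\mathcal O(g)}\varphi(m)\le\deg g$.
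\end{enumerate}
\end{lem}

\begin{proof}
There are at most $q$ points of norm $q$, so $\prod_\m(1+e^{-3w(\m)})$ converges, which gives (a). For (b), let $\zeta$ be a root of $\Phi_m$. The points in question are primes of $\Z[\zeta]$ dividing both $f(\zeta)$ and $f'(\zeta)$. One of these numbers is nonzero, and all their conjugates are at most $n^3$ in modulus. Part (c) follows from $\sum_{m\mid m'}\varphi(m)=m'$ and the choice of $\eps$.
\end{proof}

\subsection{Lattices}

For a Euclidean lattice $\mathcal L$ put $\Theta_u(\mathcal L)=\sum_{y\in\mathcal L}e^{-\pi|y|^2/u^2}$. Determinants of lattices are covolumes in their real span, and the zero lattice has determinant $1$. Put $t=10(\ell+2)$.

\begin{thm}[{\cite[Theorems 1.2 and 1.3]{RS}}]\label{thm:RS}
If $\mathcal L$ has rank $r\le n$ and all its sublattices have determinant at least $1$, then $\Theta_{1/t}(\mathcal L)\le3/2$ and $\Theta_t(\mathcal L)\le2t^r$.
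\end{thm}

The function $\psi(W)=\log\det W-\rk W$ on subgroups of $\Z^L$ is submodular (see \cite{Grayson}):
\[
\psi(W+W')+\psi(W\cap W')\le\psi(W)+\psi(W').
\]
For a subgroup $\Lambda\le\Z^L$ we put
\[
\lambda_L(\Lambda)=L+\min_{W\le\Lambda}\psi(W).
\]

\section{Anti-concentration modulo ideals}\label{sec:mix}

Call an ideal $\bb$ of $\Z[x]$ \emph{regular} if $(\bb:sx)=\bb$. Points are regular, and so are intersections of regular ideals. Put
\[
h(\bb)=\min\Big\{\tau,\ \inf_g\big(\deg g+\log\Nm(\bb:g)\big)\Big\},
\]
where $g$ runs over products of cyclotomic polynomials, including $g=1$. Only those with $\deg g\le\tau$ matter. For an additive subgroup $\Lambda$ of $\Z[x]$ put
\[
\Lambda^\flat=\{f: f,xf,x^2f,x^3f\in\Lambda\}.
\]

\begin{prop}\label{prop:mix}
Let $\bb$ be regular and $v\in\Z[x]$. Let $P=\sum_{j\in I}\omega_jx^j$, where $I\subseteq[1,n-1]$ is an interval of at least $n/20$ integers.
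\begin{enumerate}[label=(\alph*)]
\item We have $\Pr(P\in\bb+v)\le3e^{-h(\bb)}$.
\item If $[\Lambda^\flat:\Lambda^\flat\cap\bb]\le D$, then $\Pr(P\in\Lambda+v)\le(3De^{-h(\bb)})^{1/4}$.
\end{enumerate}
\end{prop}

We need two lemmas on lattices. Put $u=et$.

\begin{lem}\label{lem:gauss}
If $L\le n$ and $\Lambda\le\Z^L$, then $u^{-L}\Theta_u(\Lambda)\le3e^{-\lambda_L(\Lambda)}$.
\end{lem}

\begin{proof}
Let $W\le\Lambda$ minimize $\psi$, and let $r=\rk W$. Then $W$ is primitive in $\Lambda$. View $\Lambda/W$ as a lattice in the orthogonal complement of $W$. Comparing $W$ with larger subgroups shows that $e^{-1}(\Lambda/W)$ satisfies the hypothesis of Theorem~\ref{thm:RS}. Comparing it with smaller subgroups shows the same for $eW^*$, because the primitive sublattices of the dual $W^*$ are the duals of the torsion-free quotients of $W$. By Poisson summation,
\[
\Theta_u(W)=\frac{u^r}{\det W}\Theta_{1/t}(eW^*)\le\frac{3u^r}{2\det W},
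\qquad\text{while}\qquad \Theta_u(\Lambda/W)\le2t^{L-r}.
\]
A Gaussian sum over a translate of $W$ is at most the sum over $W$, so $\Theta_u(\Lambda)\le\Theta_u(W)\Theta_u(\Lambda/W)$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:ideal}
Let $\bb$ be an ideal, and write $\lambda_k=\lambda_k(\bb\cap\Z[x]_{<k})$. If $L$ is large and $\lambda_L\le L/10$, then some nonzero $g\in\Z[x]$ satisfies
\[
\deg g+\tfrac L2\log M(g)+\log\Nm(\bb:g)\le\lambda_L.
\]
\end{lem}

\begin{proof}
By submodularity, $\psi$ has a largest minimizer $W_k$ in $\bb\cap\Z[x]_{<k}$. Put $c_k=k-\rk W_k$, so that $\lambda_k=c_k+\log\det W_k\ge c_k$. Intersecting $W_{k+1}$ with $\Z[x]_{<k}$ lowers its rank by at most one. It does not increase the determinant, since the coefficients of $x^k$ are integers. Hence $\lambda_k\le\lambda_{k+1}$, and $c_k\le L/10$ for $k\le L$.

Let $W$ be $W_k$ or its isometric copy $xW_k$. Then $W\subseteq\bb\cap\Z[x]_{<k+1}$ and $\psi(W)\le\psi(W\cap W_{k+1})$. Thus $\psi(W+W_{k+1})\le\psi(W_{k+1})$, and we conclude that
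\[
W_k+xW_k\subseteq W_{k+1}.
\]
In particular $c_{k+1}\le c_k$ whenever $W_k\ne0$. So there is $k\in[3L/4,L-1]$ with $c_{k+1}=c_k$. The space $V=\Q W_k$ then has dimension $r\ge L/2$ and satisfies $\dim(V+xV)=r+1$.

Any space with this last property equals $g\Q[x]_{<r}$ for some $g$. This is clear for $r=1$. For $r\ge2$, the space $V'=\{f\in V:xf\in V\}$ has dimension $r-1$ and $V'+xV'=V$, so induction applies. Take $g\in\Z[x]$ primitive. Then $\deg g\le c_k$, and by Gauss's lemma $W_k=gU$, where $U\subseteq(\bb:g)$ is a subgroup of finite index in $\Z[x]_{<r}$.

Each Gram--Schmidt vector of the basis $g,xg,\dots,x^{r-1}g$ is $g$ times a monic real polynomial, so has length at least $M(g)$. Therefore
\[
\det W_k\ge M(g)^r\,[\Z[x]_{<r}:U].
\]
The images of the groups $\Z[x]_{<j}$ in $\Z[x]/(\bb:g)$ increase strictly with $j$ until they fill the ring. For $j=r$ the image has at most $[\Z[x]_{<r}:U]\le e^{L/10}<2^r$ elements, so it is the whole ring. Hence $\Nm(\bb:g)\le[\Z[x]_{<r}:U]$, and the lemma follows from $\lambda_k\le\lambda_L$.
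\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mix}]
Write $\omega_j=a+s\omega_j'$, where $\omega'_j$ has span $1$, and replace $\Lambda$ by $\{f:sf\in\Lambda\}$. As $\bb$ is regular, this reduces us to the case $s=1$. Then $|\widehat\mu(\xi)|\le e^{-\kappa\|\xi\|^2}$ on $\mathbb R/\Z$ for some $\kappa>0$, where $\|\cdot\|$ is the distance to $\Z$. The characters of $\Z[x]$ are the sequences $(\xi_j)_{j\ge0}$ in $\mathbb R/\Z$. Integrating against the Haar probability measure on the annihilator $\Lambda^\perp$, we get
\[
\Pr(P\in\Lambda+v)\le\rho_{I,\kappa}(\Lambda):=\int_{\Lambda^\perp}\exp\Big(-\kappa\sum_{j\in I}\|\xi_j\|^2\Big)\,d\xi.
\]
Let $I'$ be $I$ without its last three elements. We claim that
\begin{equation}\label{eq:rho}
\rho_{I',\kappa/4}(\Lambda_1)\le3e^{-h(\bb)}\qquad\text{for every subgroup }\Lambda_1\subseteq\bb.
\end{equation}
This implies (a).

To prove \eqref{eq:rho}, put $K=\lceil4\pi u^2/\kappa\rceil$, and choose $K$ disjoint intervals $I_i\subseteq I'$ of a common length $L\asymp n/\ell^2$. By H\"older's inequality, the left side is at most $\max_i\rho_{I_i,\pi u^2}(\Lambda_1)$. Bound each factor $e^{-\pi u^2\|\xi_j\|^2}$ by the periodized Gaussian and apply Poisson summation. This gives
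\[
\rho_{I_i,\pi u^2}(\Lambda_1)\le u^{-L}\Theta_u(\Lambda_1\cap\Z^{I_i})\le u^{-L}\Theta_u(\bb\cap\Z[x]_{<L})\le3e^{-\lambda_L},
\]
where we used $(\bb:x)=\bb$ and Lemma~\ref{lem:gauss}. If $\lambda_L>\tau$ we are done. Otherwise Lemma~\ref{lem:ideal} gives a polynomial $g$ with $\log M(g)\le2\tau/L=o((\log\ell/\ell)^3)$. We may remove its factors $x$, and then $\pm g$ is a product of cyclotomic polynomials by Fact~\ref{fact:dob}. So $\lambda_L\ge h(\bb)$, proving \eqref{eq:rho}.

For (b), let $\xi^{(0)},\dots,\xi^{(3)}$ be independent Haar elements of $\Lambda^\perp$. The annihilator of an intersection is the sum of the annihilators, so the sequence $\eta_j=\sum_i\xi^{(i)}_{j+i}$ is a Haar element of $(\Lambda^\flat)^\perp$. Also $\|\eta_j\|^2\le4\sum_i\|\xi^{(i)}_{j+i}\|^2$. Therefore
\[
\rho_{I,\kappa}(\Lambda)^4\le\rho_{I',\kappa/4}(\Lambda^\flat)\le D\,\rho_{I',\kappa/4}(\Lambda^\flat\cap\bb),
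\]
the last step because $(\Lambda^\flat)^\perp$ has index at most $D$ in $(\Lambda^\flat\cap\bb)^\perp$. Now apply \eqref{eq:rho}.
\end{proof}

\section{Multiple roots of large norm}\label{sec:large}

A \emph{cluster} is an ideal $(p,B)$ with $B$ of one of the forms
\[
\pi^3\ \ (\deg\pi=1),\qquad \pi^2\ \ (\deg\pi\ge2),\qquad \pi_1^2\pi_2^2\ \ (\pi_1\ne\pi_2\text{ linear}),
\]
where the corresponding ideals $(p,\pi)$ or $(p,\pi_i)$ are non-resonant points. We call them the points of the cluster. A \emph{cluster of $R$} is a cluster containing $R$. Put $\sigma=\tau/10$.

\begin{prop}\label{prop:large}
With probability at least $1-e^{-c\tau}$, every point of every cluster of $R$ has weight less than $\sigma$.
\end{prop}

\subsection{Auxiliary polynomials}

We use three linear maps $z\colon\Z[x]\to A^r$:
\begin{align*}
r=2:&\quad A=\Z[x],& z(f)&=(f(x),f'(x)),\\
r=3:&\quad A=\Z[x],& z(f)&=(f(x),f'(x),f''(x)),\\
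r=4:&\quad A=\Z[x,y],& z(f)&=(f(x),f'(x),f(y),f'(y)).
\end{align*}
The next lemma finds one more equation for the common zeros of $z(P+Q)$. The equation depends on $Q$ alone.

\begin{lem}\label{lem:descent}
Let $S,N\ge n$, with $N$ an integer. Let $G_0$ be a prime element of $A$ of size at most $S$; if $r\ge3$ we also allow $G_0=0$. Let $P,Q$ be independent random elements of $\BB$. Suppose that
\begin{equation}\label{eq:nonzero}
\Pr\big(F(z(-Q))\equiv0\bmod G_0\big)\le\delta
\end{equation}
for every $F\in A[u_1,\dots,u_r]$ which is nonzero modulo $G_0$ and has degree at most $N$ in the $u_i$. Then there is $G_Q\in A\setminus(G_0)$, depending only on $Q$ and of size at most $(SN)^C$, such that
\[
\Pr\big(G_Q\notin(G_0,z(P+Q))\big)\le\delta+S^CN^{-1/4}.
\]
If $r=2$ and $G_0$ is non-constant, $G_Q$ can be taken to be an integer.
\end{lem}

\begin{proof}
Let $P_1,\dots,P_N$ be independent copies of $P$, independent of $Q$. Let $k\le2$ be the number of variables of $A$, and put $D=\lceil(50N)^{1/r}\rceil$. We seek $F\ne0$ with $F(z(P_i))=0$ for all $i$, of degree less than $D$ in each $u_j$ and less than $nD$ in each variable of $A$. There are $D^r(nD)^k$ unknown coefficients and at most $25N(nD)^k$ linear equations, with entries bounded by $n^{O(D)}$. Siegel's lemma gives a solution of size $O(nD)$. Divide it by the greatest common divisor in $A$ of its coefficients. The resulting $F$ still has size $O(nD)$, and is nonzero modulo $G_0$.

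The element $G=F(z(-Q))$ has size $O(nN^{1/r})$. It lies in each ideal $(z(P_i+Q))$, because $z(-Q)\equiv z(P_i)$ modulo that ideal. Since $F$ is independent of $Q$, we have $G\notin(G_0)$ with probability at least $1-\delta$.

In that case we replace $G$ by an element $G^*\in(G_0,G)\setminus(G_0)$ as follows. If $r\ge3$, let $G^*=G$. If $r=2$ and $G_0=\pm p$, reduce the coefficients of $G$ into $[0,p)$. If $r=2$ and $G_0$ is non-constant, take the resultant of $G_0$ and $G$. By Fact~\ref{fact:size}, $G^*$ lies in a deterministic set $\mathcal F\subseteq A\setminus(G_0)$ of elements of size at most $(SN)^C$, with
\[
\log|\mathcal F|\le S^CN^{3/4}.
\]
Indeed, the exponent of $N$ is $(k+1)/r\le3/4$ for $r\ge3$, and $1/2$ for $r=2$.

Put $\eta=(\log|\mathcal F|+\log N)/N$. Given $Q$, call an element of $\mathcal F$ \emph{bad} if it lies outside $(G_0,z(P+Q))$ with conditional probability more than $\eta$. The probability that some bad element lies in all $N$ ideals $(G_0,z(P_i+Q))$ is at most $|\mathcal F|e^{-\eta N}=1/N$. So outside a set of values of $Q$ of probability at most $\delta+1/N$, some element of $\mathcal F$ is not bad. Let $G_Q$ be such an element, and let $G_Q=1$ if there is none.
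\end{proof}

\subsection{A zero estimate}

We now verify \eqref{eq:nonzero}.

\begin{lem}\label{lem:zero}
Let $\Bbbk$ be algebraically closed and $r\le4$, and assume that $\Bbbk$ has characteristic $0$ or that $r=2$. Let $Y_1,\dots,Y_r$ be independent finitely supported random vectors in $\Bbbk^r$. Suppose that each gives mass at most $\delta$ to every coset of every proper irreducible algebraic subgroup of degree at most $N$, where $N\ge2$. Then every nonzero polynomial of degree at most $N$ vanishes at $Y_1+\dots+Y_r$ with probability at most $N^C\delta^c$.
\end{lem}

\begin{proof}
Put $Z_j=Y_1+\dots+Y_j$. We show by induction on $j\le r$ that $\Pr(Z_j\in V)\le N^C\delta^c$ for every Zariski closed $V$ of dimension less than $j$ and degree at most $N^{2^{r-j}}$. Here the degree is the sum of the degrees of the components. For $j=1$, use the trivial subgroup.

For $j\ge2$ we may assume that $V$ is irreducible of dimension $j-1$. If $Y_j'$ is an independent copy of $Y_j$, then by Cauchy--Schwarz
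\[
\Pr(Z_j\in V)^2\le\Pr\big(Z_{j-1}\in(V-Y_j)\cap(V-Y_j')\big).
\]
Let $\Gamma=\{a:V+a=V\}$. If $Y_j-Y_j'\notin\Gamma$, the intersection has dimension less than $j-1$ and degree at most $(\deg V)^2$, so the induction hypothesis applies. It remains to note that $\Pr(Y_j-Y_j'\in\Gamma)\le N^2\delta$. In characteristic $0$, the group $\Gamma$ is a proper linear subspace. If $r=2$, then $V$ is a curve of degree at most $N$, and $\Gamma=\bigcap_{v\in V}(V-v)$ is either a translate of $V$ or has at most $N^2$ points.
\end{proof}

Given $G_0$, let $\Bbbk$ be an algebraic closure of the fraction field of $A/(G_0)$, and let $\alpha,\beta\in\Bbbk$ be the images of $x,y$. Assume that the characteristic is $0$ if $r\ge3$, and that $\alpha\ne\beta$ if $r=4$. Then the image of $z(f)$ in $\Bbbk^r$ can be identified with the class of $f$ in $\Bbbk[X]/(\chi)$, where $\chi$ is $(X-\alpha)^2$, $(X-\alpha)^3$ or $(X-\alpha)^2(X-\beta)^2$.

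Let $\Lambda\le\Z[x]$ be the preimage of a linear hyperplane. Since $\deg\chi\le4$, the elements whose products with $1,X,X^2,X^3$ all lie in this hyperplane form a proper ideal of $\Bbbk[X]/(\chi)$. Hence
\begin{equation}\label{eq:flat}
\Lambda^\flat\subseteq\{f:f(\alpha)=0\},\qquad\text{or $r=4$ and}\qquad\Lambda^\flat\subseteq\{f:f(\beta)=0\}.
\end{equation}

Split $[1,n-1]$ into $13$ intervals of length at least $n/20$. We call the corresponding partial sums of $R$ \emph{blocks}.

\begin{lem}\label{lem:nondeg}
Let $Q$ be a fixed polynomial plus a sum of $r$ distinct blocks. Then \eqref{eq:nonzero} holds with $\delta=N^Ce^{-c\tau}$ in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $r=2$ and $G_0$ is a prime $p\nmid s$.
\item $r=2$ and $G_0$ is non-constant and irreducible, and is neither $\pm x$ nor $\pm\Phi_m$ with $\varphi(m)<\sigma$.
\item $r\ge3$ and $G_0=0$.
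\item $r=4$ and $G_0\ne\pm(x-y)$ is irreducible and depends on both variables.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:zero} it suffices to bound the mass that a block gives to a coset of $\Lambda=z^{-1}(\Gamma)$, where $\Gamma$ is a proper irreducible subgroup of degree at most $N$. We use Proposition~\ref{prop:mix}(b). The ideal $\bb=\{f:f(\alpha)=0\}$ is $(p)$ in case (i), is $(G_0)$ in case (ii), and is $0$ in the other cases, as is the ideal attached to $\beta$. It is regular, and $h(\bb)\ge\sigma$. So \eqref{eq:flat} finishes the proof if $\Gamma$ lies in a hyperplane, which is automatic in characteristic $0$.

In case (i), $\Gamma$ may also be a curve other than a line. Let $T$ be multiplication by $X$ on $\Bbbk[X]/(X-\alpha)^2$. Then $T^p$ is the scalar $\alpha^p$, which has infinite order. A $T$-invariant irreducible curve is therefore a line, so $T\Gamma\ne\Gamma$. By B\'ezout's theorem $z(\Lambda^\flat)\subseteq\Gamma\cap T^{-1}\Gamma$ has at most $N^2$ elements. Hence $[\Lambda^\flat:\Lambda^\flat\cap(p)]\le N^2$.
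\end{proof}

\subsection{Proof of Proposition~\ref{prop:large}}

Call $p$ \emph{critical} if $R$ has a non-resonant multiple point of weight at least $\sigma$ above $p$. Say that an event is \emph{$(j,S)$-rare} if its probability is at most $S^Ce^{-c\tau}$ conditionally on any values of all coefficients outside the first $j$ blocks. We always take $S\ge n$.

A fixed non-resonant point $\m$ of weight at least $\sigma$ has $h(\m)\ge\sigma$, since a cyclotomic product in $\m$ has degree at least $\varphi(\ord\m)\ge\sigma$. So the event $R\in\m$ is $(1,n)$-rare, by Proposition~\ref{prop:mix}(a).

The five steps below follow one scheme. Suppose that an earlier step used $j$ blocks. Let $P$ be their sum and $Q=R-P$, and leave the next $r$ blocks random. Apply Lemmas~\ref{lem:descent} and~\ref{lem:nondeg}, condition on $Q$, and apply the earlier step to the now fixed $G_Q$. The total probability is at most
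\[
N^Ce^{-c\tau}+S^CN^{-1/4}+(SN)^Ce^{-c\tau}.
\]
With $N=\lceil e^{c'\tau}\rceil$ and $c'$ small, this shows that the new event is $(j+r,S)$-rare. By Fact~\ref{fact:size}, a statement about a polynomial of size at most $S$ follows from the same statement for its prime factors.

\emph{Step 1. For a prime $p\nmid s$ with $\log p\le S$, the event that $p$ is critical is $(3,S)$-rare.} Use case (i). At most $\deg G_Q$ points above $p$ contain $G_Q$, and we apply the bound for a fixed point to each.

\emph{Step 2. Let $0\ne G\in\Z[x]$ have size at most $S$. The event that $G$ lies in a non-resonant multiple point of $R$ above a critical prime is $(5,S)$-rare.} We may assume that $G$ is prime. If it is constant, use Step 1; if $G=\pm x$, the event is empty. If $G=\pm\Phi_m$ with $\varphi(m)<\sigma$, non-resonance gives $\log p\le\eps\sigma$, and we sum Step 1 over these $e^{o(\tau)}$ primes. Otherwise use case (ii), and apply Step 1 to the prime factors of the integer $G_Q$.

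\emph{Step 3. The event that $R$ has a cluster $(p,\pi^3)$ with $p$ critical is $(8,n)$-rare.} The point $(p,\pi)$ contains $R,R',R''$. Use case (iii) with $r=3$, and apply Step 2 to $G_Q$.

\emph{Step 4. Let $0\ne G\in\Z[x,y]$ have size at most $S$. Consider the event that $G(a,b)=0$ for distinct multiple roots $a,b\in\overline{\FF_p}$ of $R$, where $p$ is critical and both roots belong to non-resonant points. This event is $(9,S)$-rare.} We may assume that $G$ is prime. If it depends on at most one variable, use Step 2; if $G=\pm(x-y)$, the event is empty. Otherwise use case (iv). The resultant of $G$ and $G_Q$ in $y$ is a nonzero element of $\Z[x]\cap(G,G_Q)$, and we apply Step 2 to it.

\emph{Step 5. The same event without the condition $G(a,b)=0$ is $(13,n)$-rare.} Use case (iii) with $r=4$, and apply Step 4 to $G_Q$.

A cluster of $R$ with a point of weight at least $\sigma$ lies above a critical prime, and so falls under Step 3 or Step 5. \qed

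\section{Resonant multiple roots}\label{sec:resonant}

Let $E_m$ be the event that $R$ has a resonant multiple point of order $m$. It depends only on $(R(\zeta_m),R'(\zeta_m))$, where $\zeta_m$ is a primitive $m$th root of unity. Let $\GG_m$ be the family of subgroups of $\Z[x]$ consisting of the resonant points of order $m$ and the groups
\[
\{f:af(\zeta_m)+bf'(\zeta_m)=0\},\qquad(a,b)\in\overline\Q^2\setminus\{0\}.
\]
In this section we fix $\omega_0$, split $[1,n-1]$ into three nearly equal intervals, and write accordingly $R=x^n+\omega_0+P_1+P_2+P_3$.

\begin{lem}\label{lem:one}
Let $m\le n^3$. Replace the laws of $P_1,P_2,P_3$ by arbitrary laws on their supports, keeping them independent. If each law gives mass at most $\delta$ to every coset of every member of $\GG_m$, then $\Pr(E_m)\le n^C\delta^c$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:descent} with $r=2$, $G_0=\Phi_m$, $P=P_1$ and $Q=R-P_1$, using Lemma~\ref{lem:zero} for $P_2,P_3$. At most $(nN)^C$ points contain both $\Phi_m$ and $G_Q$. Given $Q$, each resonant point of order $m$ contains $R$ with probability at most $\delta$. So
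\[
\Pr(E_m)\le N^C\delta^c+n^CN^{-1/4}+(nN)^C\delta.
\]
Take $N=\lceil n\delta^{-c'}\rceil$ with $c'$ small.
\end{proof}

\begin{lem}\label{lem:joint}
Let $\MM$ be finite, and let $\Lambda_m\in\GG_m$ for $m\in\MM$. Under its original law, each $P_i$ lies in a given coset of $\Lambda=\bigcap_m\Lambda_m$ with probability at most
\[
2\exp\Big(-\tfrac14\min\Big\{\tau,\ \eps\sum_{m\in\MM}\varphi(m)\Big\}\Big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:flat}, $\Lambda^\flat\subseteq\bb=\bigcap_m\bb_m$, where $\bb_m$ is either $(\Phi_m)$ or a resonant point of order $m$. Let $g$ be a cyclotomic product of degree at most $\tau$. The $m$ with $g\in\bb_m$ satisfy $\eps\sum\varphi(m)\le\deg g$, by Lemma~\ref{lem:points}(c). For the other $m$ we have $(\bb:g)\subseteq\bb_m$, so they satisfy $\eps\sum\varphi(m)\le\log\Nm(\bb:g)$. This bounds $h(\bb)$ from below, and we apply Proposition~\ref{prop:mix}(b).
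\end{proof}

Together the two lemmas give
\begin{equation}\label{eq:Em}
\Pr(E_m)\le n^C\exp\big(-c\min\{\tau,\eps\varphi(m)\}\big)\qquad(m\le n^3).
\end{equation}
The events $E_m$ are not independent, but their savings can be multiplied at the cost of a factor $\eps/\ell$ in the exponent.

\begin{prop}\label{prop:product}
Let $\MM$ be a set of integers with $\varphi(m)\ge\ell^2$ for all $m\in\MM$ and $\tau/2\le\sum_{m\in\MM}\varphi(m)\le\tau$. Then $X=\bigcap_{m\in\MM}E_m$ has probability at most $\exp(-c\eps^2\tau/\ell)$.
\end{prop}

\begin{proof}
A \emph{box} is a nonempty event $B_1\times B_2\times B_3$, where $B_i$ is a set of possible values of $P_i$. Put $\gamma=\eps\tau/200$ and $\theta=c_1\eps/\ell$, with $c_1$ a small constant. Suppose that $\Pr(X)\ge e^{-\theta\gamma}$, and choose a box $B$ maximizing
\[
\Pr(X\cap B)/\Pr(B)^{1-\theta}.
\]
The maximum is at least $\Pr(X)$ and at most $\Pr(B)^\theta$. Hence $\Pr(B)\ge e^{-\gamma}$, and
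\begin{equation}\label{eq:dense}
\Pr(X\cap B)\ge e^{-2\gamma}=e^{-\eps\tau/100}.
\end{equation}

Fix $m\in\MM$ and put $\delta_m=e^{-\eps\varphi(m)/200}$. Remove from $B_i$, one at a time, cosets of members of $\GG_m$ which meet the remaining set in more than a $\delta_m$ proportion of the mass of $B_i$. This stops after at most $1/\delta_m$ removals, and leaves a set $U_{m,i}$. Put $U_m=U_{m,1}\times U_{m,2}\times U_{m,3}$. Either $\Pr(U_m\mid B)\le\delta_m^{1/2}$, or Lemma~\ref{lem:one} applies to the laws conditioned on $U_m$, with $\delta=\delta_m^{1/2}$. As $\eps\varphi(m)/\ell\to\infty$, in both cases
\[
\Pr(E_m\cap U_m\mid B)\le e^{-c\eps\varphi(m)}.
\]

Partition $U_m$ into boxes according to the values of all $P_i(\zeta_m)$ and $P_i'(\zeta_m)$. These are algebraic integers whose conjugates are at most $n^3$ in modulus. Two distinct algebraic integers differ by at least $1$ in some embedding, so there are at most $e^{C\varphi(m)\ell}$ boxes. The set $E_m\cap U_m$ is a union of some of them, say of the boxes $B'$. The maximality of $B$ and H\"older's inequality give
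\[
\frac{\Pr(X\cap U_m)}{\Pr(X\cap B)}\le\sum_{B'}\Pr(B'\mid B)^{1-\theta}\le e^{C\theta\varphi(m)\ell}\,\Pr(E_m\cap U_m\mid B)^{1-\theta}\le\frac14,
\]
if $c_1$ is small enough.

By Markov's inequality, at least half of the mass of $X\cap B$ lies outside $U_m$ for a set of $m$ with $\sum\varphi(m)\ge\tau/4$. For each such outcome there are $i$ and $\MM'\subseteq\MM$, with $\sum_{m\in\MM'}\varphi(m)\ge\tau/12$, such that $P_i$ lies in a removed coset for every $m\in\MM'$. The number of choices of $i$, $\MM'$ and these cosets is at most $3\prod_m(1+1/\delta_m)\le3e^{\eps\tau/100}$. By Lemma~\ref{lem:joint}, each choice has probability at most $2e^{-\eps\tau/48}$. Thus
\[
\Pr(X\cap B)\le12e^{\eps\tau/100-\eps\tau/48},
\]
which contradicts \eqref{eq:dense}.
\end{proof}

\begin{cor}\label{cor:resonant}
Outside an event of probability $\exp(-c\eps^2\tau/\ell)$, if $R$ is separable then its resonant multiple points have total weight at most $6\tau\ell$, and each has weight at most $\sigma$.
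\end{cor}

\begin{proof}
If $R$ is separable, a multiple point has weight at most $n\log|\disc(R)|=O(n^2\ell)$. So $E_m$ can occur only for $m\le n^3$. By \eqref{eq:Em}, we may assume that $E_m$ fails whenever $\varphi(m)>\sigma/(3\ell)$. Lemma~\ref{lem:points}(b) then gives the bound on individual weights.

A set $\MM$ as in Proposition~\ref{prop:product} has $\sum_{m\in\MM}m\le n$, so there are at most $n^{2\sqrt n}$ such sets. We may therefore assume that none of the corresponding events $X$ occurs. The $m$ with $\varphi(m)\ge\ell^2$ for which $E_m$ holds then have $\sum\varphi(m)\le\tau$. The remaining $m$ have $\sum\varphi(m)\le\ell^5\le\tau$. Apply Lemma~\ref{lem:points}(b) again.
\end{proof}

\section{The total weight of the multiple roots}\label{sec:sieve}

Consider a family $\mathcal S$ of clusters, no two sharing a point, and let $J_{\mathcal S}$ be their intersection. The \emph{load} of an integer $m$ is the total weight of the points of order $m$ in $\mathcal S$. Call $\mathcal S$ \emph{balanced} if every $m$ has load at most $3\eps\varphi(m)$. A single cluster is balanced.

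\begin{lem}\label{lem:balanced}
If $\mathcal S$ is balanced and $\Nm J_{\mathcal S}\le e^\tau$, then $\Pr(R\in J_{\mathcal S})\le3/\Nm J_{\mathcal S}$. Moreover, $\sum_{\mathcal S}(\Nm J_{\mathcal S})^{-4/5}=O(1)$.
\end{lem}

\begin{proof}
Let $g$ be a cyclotomic product of degree at most $\tau$. Each point occurs in its cluster with exponent at most $3$. By Lemma~\ref{lem:points}(c),
\[
\log\Nm(J_{\mathcal S}:g)\ge\log\Nm J_{\mathcal S}-3\sum_{m\in\mathcal O(g)}3\eps\varphi(m)\ge\log\Nm J_{\mathcal S}-\deg g.
\]
So $h(J_{\mathcal S})=\log\Nm J_{\mathcal S}$, and Proposition~\ref{prop:mix}(a) applies. The sum is at most $\prod_J(1+(\Nm J)^{-4/5})$, where $J$ runs over all clusters. This product converges, because
\[
\sum_J(\Nm J)^{-4/5}\le\sum_p\Big(p^{1-12/5}+\sum_{k\ge2}p^{k-8k/5}+p^{2-16/5}\Big)<\infty.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:mult}
Outside an event of probability $e^{-c\tau}$, the following holds if $R$ is separable. For every integer $k\ge50\ell$, the points $\m$ with $w(\m)\le\sigma$ and $\mult_\m(R)\ge k$ have total weight less than $5\tau\ell/k$.
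\end{lem}

\begin{proof}
If this fails for some $k$, there is a set $\mathcal T$ of such points whose total weight $w$ satisfies $w\le\tau/5$ and $kw\ge5\tau\ell$. Indeed, take all of them, or else a subset of weight between $\tau/10$ and $\tau/5$. Then $R$ lies in the regular ideal $J=\bigcap_{(p,\pi)\in\mathcal T}(p,\pi^k)$.

Fix $k$ and any such set $\mathcal T$ which consists of multiple points of at least one separable member of $\BB$. For $\varphi(m)\le\tau$ we have
\[
\sum_{\m\in\mathcal T}\mult_\m(\Phi_m)w(\m)\le3\varphi(m)\ell+\varphi(m)\sum_{p\mid m}\log p\le4\varphi(m)\ell,
\]
by Lemma~\ref{lem:points}(b) and because $\Phi_m$ is separable modulo $p\nmid m$. Hence $\log\Nm(J:g)\ge kw-4\ell\deg g$ for every cyclotomic product $g$ of degree at most $\tau$. It follows that $h(J)=\tau$, and $\Pr(R\in J)\le3e^{-\tau}$. By Lemma~\ref{lem:points}(a) there are $O(ne^{3\tau/5})$ choices of $k$ and $\mathcal T$.
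\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
Assume that $R$ is separable and that the conclusions of Proposition~\ref{prop:large}, Corollary~\ref{cor:resonant} and Lemma~\ref{lem:mult} hold. We also assume the following.
\begin{enumerate}[label=(\alph*)]
\item No balanced family of clusters of $R$ has $\tau/2\le\log\Nm J_{\mathcal S}\le\tau$. By Lemma~\ref{lem:balanced}, this fails with probability $O(e^{-\tau/10})$.
\item For each prime $p\le H$ with $p\nmid s$, the root $0$ of $R\bmod p$ has multiplicity at most $\tau$. This fails with probability at most $e^{-c\tau}$.
\end{enumerate}
The total probability discarded is at most $\exp(-c\eps^2\tau/\ell)\le\exp(-2n/\ell^6)$.

Choose a maximal balanced family $\mathcal S$ of clusters of $R$. Every cluster of $R$ has norm at most $e^{4\sigma}<e^{\tau/2}$, and subfamilies of $\mathcal S$ are balanced. So (a) implies $\log\Nm J_{\mathcal S}<\tau/2$. Call $m$ \emph{saturated} if its load exceeds $\eps\varphi(m)$. The saturated $m$ satisfy $\sum\varphi(m)\le\tau/\eps$.

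Call a multiple point of $R$ \emph{exceptional} if it is resonant, has saturated order, or occurs in $\mathcal S$. By Corollary~\ref{cor:resonant} and Lemma~\ref{lem:points}(b), the exceptional points have total weight $O(\tau\ell/\eps)$. A point of multiplicity at least $3$ is resonant or belongs to a cluster of $R$, so it has weight at most $\sigma$. Lemma~\ref{lem:mult} therefore gives
\[
\sum_{\m\text{ exceptional}}\mult_\m(R)\,w(\m)\le50\ell\cdot O(\tau\ell/\eps)+\sum_{k\le n}\frac{5\tau\ell}k=O(\tau\ell^2/\eps).
\]

A cluster of $R$ with no exceptional point could be added to $\mathcal S$, since it raises only the loads of unsaturated $m$, each by at most $2\eps\varphi(m)$. So there is no such cluster. Above each prime, the non-exceptional multiple points thus amount to at most one double root in $\FF_p$.

Now let $p\nmid s$ and $d_p\ge3$. If $p>H$, then $0$ is not a multiple root modulo $p$, as otherwise $\omega_0=\omega_1=0$. So there is an exceptional point above $p$, and $d_p\log p$ is at most twice the contribution of $p$ to the last sum. The primes $p\le H$ add a further $O(\tau)$, by (b). Altogether
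\[
\sum_{p\nmid s,\ d_p\ge3}d_p\log p=O(\tau\ell^2/\eps)=n\ell^{-3+o(1)}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

For separable $R$, let $\Delta$ be the product of the discriminants of the number fields defined by its irreducible factors. Then $\disc(R)/\Delta$ is a square.

The valuation $v_p(\Delta)$ is a sum over the monic irreducible factors of $R$ in $\Z_p[x]$. A factor with ramification index $e$ and residue degree $f$ contributes $f$ times the exponent of its different, which is at most $e-1+ev_p(e)$ \cite[Chapter III, \S6]{Serre}. A ramified factor reduces modulo $p$ to a proper power of an irreducible polynomial, so the ramified factors have total degree at most $d_p$. Hence
\begin{equation}\label{eq:diff}
v_p(\Delta)\log p\le d_p(\log p+\ell)\le2\ell\,d_p\log p.
\end{equation}
If $d_p\le2$, there is at most one ramified factor and it is quadratic. Then $v_p(\Delta)\le1$ for odd $p$, and $v_p(\Delta)\le3$ for $p=2$. So outside the event in Theorem~\ref{thm:sieve}, every separable $R$ satisfies
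\begin{equation}\label{eq:powerful}
\sum_{p\nmid s,\ v_p(\Delta)\ge2}v_p(\Delta)\log p\le\frac{2n}\ell+O(1)\le\frac{3n}\ell.
\end{equation}
For $s=2$ we must also control the prime $2$.

\begin{lem}\label{lem:two}
If $s=2$, then outside an event of probability $e^{-cn/\ell^2}$, either $\disc(R)=0$ or $v_2(\Delta)\le2n+O(n/\ell)$.
\end{lem}

\begin{proof}
Let $G$ be the product of the monic irreducible factors of $R$ over $\Z_2$ whose fields have different divisible by $4$. Then $v_2(\Delta)\le2n+O(\ell\deg G)$, so it suffices to show that $\deg G<n/\ell^2$. Let $G_1$ be one of these factors and $\vartheta$ a root of it. The ideal generated by $G_1'(\vartheta)$ is the different times the conductor of $\Z_2[\vartheta]$ \cite[Chapter III, \S6]{Serre}. So $G_1'(\vartheta)\in4\Z_2[\vartheta]$, that is, $G_1'\equiv0\pmod4$. Hence $G'\equiv0\pmod4$.

Fix $\omega_0$, and write $\omega_j=a+2\omega_j'$ for $j\ge1$, with $a\in\{0,1\}$. Then $\overline R=R\bmod2$ is fixed, and $\omega_j'\bmod2$ is non-degenerate. Put $V=(x-1)^a$ and $d=n+a$. Modulo $2$, the polynomial $VR$ is $x^d$, $x^d+1$ or $x^d+x$. So either $\overline R$ is separable and $G=1$, or the operator $\mathcal D=x\frac{\partial}{\partial x}-d$ annihilates $VR$ modulo $2$.

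In the second case write $VR=GU$. Then $\mathcal D(VR)\equiv G\,\mathcal DU\pmod4$. It follows that $\mathcal DU\equiv0\pmod2$, and that $G$ divides $\frac12\mathcal D(VR)$ modulo $2$. The polynomial $\frac12\mathcal D(VR)$ is a fixed polynomial plus $\sum_j\omega_j'\mathcal D(Vx^j)$, and $\mathcal D(Vx^j)\equiv x^j\pmod 2$ when $j-d$ is odd.

Let $B$ be a fixed divisor of $\overline R$ of degree $k\ge n/\ell^2$. Given the other coefficients, divisibility of $\frac12\mathcal D(VR)$ by $B$ determines $\omega_j'\bmod2$ for all $1\le j<k$ with $j-d$ odd. So it has probability at most $e^{-2c_2k}$ for some constant $c_2>0$. Summing over $B$ gives at most
\[
e^{-c_2n/\ell^2}\prod_{\pi\mid\overline R}\big(1-e^{-c_2\deg\pi}\big)^{-1},
\]
where $\pi$ runs over irreducible factors. At most $2\sqrt n$ of them have degree at most $\frac12\log_2n$, and there are at most $n$ in all. So the product is $\exp(O(n^{1-c}))$.
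\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Minkowski's theorem, a number field $K$ of degree $d$ has
\[
|D_K|\ge(\pi/4)^d(d^d/d!)^2.
\]
Since $\pi e^2/4>5$, this is at least $5^d$ when $d$ exceeds an absolute constant $d_0$. The roots of $R$ have modulus at most $H+1$, so a separable $R$ has $O(1)$ irreducible factors of degree at most $d_0$. Hence $|\Delta|\ge c\,5^n$.

Assume \eqref{eq:powerful} and, if $s=2$, the conclusion of Lemma~\ref{lem:two}. This discards probability at most $\exp(-n/\ell^6)$. The primes with $v_p(\Delta)=1$ then have product at least
\[
c\,5^n4^{-n}e^{-O(n/\ell)}\ge(6/5)^n.
\]
Each of them divides $\disc(R)$ to an odd power.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
Assume \eqref{eq:powerful}, and let $K$ be the field defined by a factor of degree $d\ge6n/\ell$. Call an integer powerful if no prime divides it exactly once. Every powerful divisor of $D_K$ is at most $e^{3n/\ell}<3^{d/2}$ in absolute value. On the other hand, Minkowski's bound gives $|D_F|\ge3^{[F:\Q]/2}$ for every number field $F\ne\Q$.

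If $\Q\subsetneq F\subsetneq K$, then $D_F^{[K:F]}$ is a powerful divisor of $D_K$ of absolute value at least $3^{d/2}$, which is impossible. So the Galois group is primitive. Likewise $D_K$ is not powerful, so $v_p(D_K)=1$ for some $p$. Such a prime is tamely ramified, and its inertia group is generated by a transposition. A primitive group containing a transposition is $\Sym(d)$.
\end{proof}

\begin{rem}\label{rem:span}
Theorem~\ref{thm:main} and Corollary~\ref{cor:galois} hold for any span, provided that no prime $p\mid s$ divides $n(n+1)$ and that almost surely no such prime divides all of $\omega_0,\dots,\omega_{n-1}$. To see this, let $a$ be the common residue modulo $p$ of the atoms of $\mu$. Modulo $p$,
\[
(x-1)R=x^nA_1+A_0,\qquad A_1=x+a-1,\quad A_0=(\omega_0-a)x-\omega_0\ne0.
\]
A root of multiplicity $k\ge2$ is nonzero, and is a root of multiplicity at least $k-1$ of $nA_0A_1+x(A_0A_1'-A_0'A_1)$. This polynomial has degree at most $2$. It is nonzero, since its leading coefficient is $n$ or $n+1$ times that of $A_0$. So $d_p\le4$, and by \eqref{eq:diff} the bound $3n/\ell$ in \eqref{eq:powerful} holds with the primes dividing $s$ included.
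\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We first show that, outside an event of probability $O(1/n)$, a separable $R$ has $d_p\le2$ for all $p\ge e^{\ell^4}$. Otherwise $R$ has a resonant multiple point or a cluster above such a prime. In the first case, the order $m\le n^3$ of the point has $\varphi(m)\ge\ell^3/3$ by Lemma~\ref{lem:points}(b), and we sum \eqref{eq:Em}. In the second case, Proposition~\ref{prop:large} lets us assume that the cluster has norm at most $e^\tau$. Lemma~\ref{lem:balanced} then bounds the probability by $O(e^{-\ell^4/5})$.

Now apply \cite[Propositions 4.5 and 5.5]{BBK}, which make no entropy assumption, to the primes between $e^{\ell^4}$ and $\exp(\sqrt n/\ell^3)$. The reciprocals of these primes sum to $(\frac12+o(1))\ell$. The two propositions show that, with probability $1-O(1/\ell)$, there is such a prime $p$ and a multiple root of $R$ in $\FF_p$ which does not lift to a common root of $R$ and $R'$ modulo $p^2$. If also $R$ is separable and $d_p\le2$, then $p$ divides $\disc(R)$ exactly once, by \cite[Proposition 8.1]{BBK}.
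\end{proof}

\end{document}
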